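\documentclass[11pt]{amsart}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\newtheorem{example}[prop]{Example}

\title[Particle systems and Vlasov equations on long time scales]{Interacting particle systems and Vlasov equations on long time scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ particles with a smooth mean-field interaction on time intervals far longer than the $\log N$ of the classical mean-field limit. Without any stability assumption, we show that the particle statistics is shadowed by a solution of the Vlasov equation with a vanishing external force, and hence obeys the Casimir bounds of the initial distribution. For potentials with finitely many Fourier modes this holds for times $o(N^{2/7})$ for Newtonian and $o(N^{1/3})$ for relativistic particles. With a noise that may be smaller than every power of $N$, it holds for relativistic particles up to time $N^{1-\eps}$, almost the time at which collisional relaxation is expected. We deduce the same lower bounds for the lifetime of quasi-stationary states.
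\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The description of a large particle system by a self-consistent field goes back to Jeans and Vlasov. Consider $N$ particles with positions $x_i\in\T^d$ and momenta $v_i\in\R^d$, obeying
\begin{equation}\label{eq:particles}
dx_i=\nabla h(v_i)\,dt,\qquad dv_i=-\frac1N\sum_{j=1}^N\nabla U(x_i-x_j)\,dt+\sigma\,dB_i .
\end{equation}
Here $U$ is a smooth even potential, the $B_i$ are independent Brownian motions, and
\[
h(v)=h_c(v)=\frac{|v|^2}{1+\sqrt{1+|v|^2/c^2}},\qquad c\in[1,\infty],
\]
is the kinetic energy with speed of light $c$. The Newtonian case is $c=\infty$. For $\sigma=0$, the solutions of \eqref{eq:particles} are the critical points of a mean-field action.

Gladbach and Kepka \cite{GK} study such actions on a fixed time interval and relate their critical points and $N$-particle minimizers to Vlasov equations. For the Cauchy problem, Braun and Hepp \cite{BH} and Dobrushin \cite{Dob} showed that the particle statistics $\mu_t=\frac1N\sum_i\delta_{(x_i(t),v_i(t))}$ follows the Vlasov equation, with an error that grows exponentially in time. This covers times up to a small multiple of $\log N$. Near unstable states the approximation does break down on this scale, see Han-Kwan and Nguyen \cite{HKN}.

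The applications concern much longer times. A galaxy, a plasma or a long-range spin system settles quickly into a \emph{quasi-stationary state}, which is not a thermal equilibrium. The theory of Lynden-Bell \cite{LB} rests on the premise that throughout this stage the phase-space density can be mixed but not concentrated, as in the Vlasov equation. According to Lenard and Balescu, the premise should fail only at times of order $N$, or later; see the review \cite{CDR}. It is not a conservation law of \eqref{eq:particles}, and thermal equilibrium violates it in general.

In this article we prove the premise on time scales that are powers of $N$. We compare $\mu_t$ with solutions of
\begin{equation}\label{eq:Vlasov}
\partial_tg+\dive_x(\nabla h\,g)-\dive_v\big(\nabla(U*g^x+w)\,g\big)=\frac{\sigma^2}{2}\Delta_vg,\qquad g_0=f_0,
\end{equation}
where $g^x$ is the spatial marginal and $w=w(t,x)$ is a small external potential. In the next two statements, $f_0$ is a bounded probability density with compact support, the particles are initially independent with law $f_0$, and $\|\cdot\|$ is the weak norm from Subsection \ref{sub:notation}. Both are special cases of Theorem \ref{thm:main}.

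\begin{theorem}\label{thm:det}
Let $U$ be a trigonometric polynomial and $\sigma=0$. Let $T_N=o(N^{2/7})$ if $c=\infty$, and $T_N=o(N^{1/3})$ if $c<\infty$. Then there are random potentials $w^N$ and solutions $g^N$ of \eqref{eq:Vlasov} with $w=w^N$ such that
\begin{equation}\label{eq:shadow}
\sup_{0\le t\le T_N}\big(\|\mu_t-g^N_t\|+\|w^N_t\|_{C^2}\big)\to0\qquad\text{in probability.}
\end{equation}
\end{theorem}

Whatever $w^N$ is, $g^N_t$ is the image of $f_0$ under a volume-preserving map. So \eqref{eq:shadow} says in particular that no region of phase space acquires a density above $\max f_0$.

An extremely weak noise extends the result almost to the collisional time.

\begin{theorem}\label{thm:noise}
Let $U\in C^\infty(\T^d)$ and $\sigma=N^{-A}$, with $A\geq1/2$ arbitrarily large. Then for every $\eps>0$ the conclusion of Theorem \ref{thm:det} holds with $T_N=N^{1-\eps}$ if $c<\infty$, and with $T_N=N^{2/3-\eps}$ if $c=\infty$. If $U$ is analytic, the same is true for $\sigma=\exp(-N^a)$, with $a=a(\eps,d)>0$.
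\end{theorem}

On these time scales the noise has no direct macroscopic effect, since $\sigma^2T_N\to0$. Its only role is to erase fine structure. As a consequence of both theorems, states that minimize the energy under the Casimir constraints persist in the $N$-particle system up to time $T_N$, see Theorem \ref{thm:stability}. Examples include:
\begin{enumerate}
\item every radially nonincreasing velocity profile, when the interaction is repulsive;
\item the unmagnetized water bag of the Hamiltonian mean-field model, at energies where thermal equilibrium is magnetized.
\end{enumerate}

To our knowledge, these are the first results on polynomial time scales for arbitrary initial distributions, and the first to approach the time $N$ with negligible dissipation. The closest earlier work is by Caglioti and Rousset \cite{CR1,CR2}. They treat certain stable stationary states up to a small power of $N$, usually quoted as $N^{1/8}$. Duerinckx and Saint-Raymond \cite{DSR} obtain finer information, namely the Lenard--Balescu correction, close to thermal equilibrium and on time scales $N^r$ with $r<1/4$. The recent progress on singular forces \cite{DJ,NN} concerns fixed time intervals.

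The proof makes no use of stability of the $N$-particle flow. In a given force field the particles are independent, and a deviation of their statistics has probability $e^{-\mathrm{const}\cdot N}$. It is therefore enough to show that, at the relevant precision, the system can generate only $e^{o(N)}$ different fields. Without noise the relevant precision is exponentially fine, and the count works because the field is analytic in time.

Uniform laws of large numbers over classes of fields were used for the mean-field limit on fixed time intervals by Holding \cite{Hol}. Our count follows Kolmogorov and Tikhomirov \cite{KT}. The idea that a feedback can concentrate a distribution only in proportion to the information it carries is familiar from control theory \cite{TL}, and the use of Girsanov's theorem to compare interacting with independent diffusions is classical.

Several questions remain open. We do not reach the time $N^{1-\eps}$ without noise, or for $c=\infty$. We do not prove that relaxation takes place at time $N$, so the optimality of Theorem \ref{thm:noise} is only expected. The Coulomb potential is covered only with a truncation, see Example \ref{ex:Coulomb}.

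\subsection{Organization of the article}
Section \ref{sec:setting} contains the notation, the quantitative shadowing result, its consequence for quasi-stationary states, and examples. In Section \ref{sec:fields} we count the fields that the particles can generate. The shadowing result is proved in Section \ref{sec:proof}, and the long-time limit is identified in Section \ref{sec:limit}.

\section{Setting, shadowing result and examples}\label{sec:setting}

\subsection{Notation}\label{sub:notation}
We write $\T^d=\R^d/2\pi\Z^d$, $z=(x,v)$, $Z=(z_1,\dots,z_N)$ and $U=\sum_k\hat U_ke^{ik\cdot x}$. The $C^2$-norm on $\T^d$ is the sum of the suprema of a function, its gradient and its Hessian. For a finite signed measure $\nu$ on $\T^d\times\R^d$ with spatial marginal $\nu^x$, we use the Hilbert norm
\[
\|\nu\|^2:=\|\nu\|_{H^{-d-2}(\T^d\times\R^d)}^2+\|\nu^x\|_{H^{-d-2}(\T^d)}^2 .
\]
By Sobolev embedding, $z\mapsto\delta_z$ is Lipschitz for this norm and bounded by a dimensional constant $C_*$. The norm metrizes narrow convergence on tight sets of probability measures, and
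\begin{equation}\label{eq:fieldnorm}
\|U*\nu^x\|_{C^2}\le C\|\nu\| .
\end{equation}

The potential generated by the particles is $\Phi(t,\cdot):=U*\mu_t^x$. The energy of a probability measure $f$ is
\[
\En(f):=\langle f,h\rangle+\tfrac12\langle f^x,U*f^x\rangle .
\]
We set $\Lambda:=1+\|D^2U\|_\infty$. The function $h_c$ increases with $c$, and uniformly in $c\geq1$,
\begin{equation}\label{eq:h}
|\nabla h|\le c,\qquad|\nabla h|^2\le2h\le|v|^2,\qquad0\le D^2h\le\mathrm{id},\qquad|D^nh|\le C_n\quad(n\ge2).
\end{equation}

\subsection{The shadowing result}
We make the following assumptions.
\begin{itemize}
\item[\textbf{(A1)}] The $z_i(0)$ are independent of each other and of the noise. Their common law $f_0$ is supported in $\{|v|\le R\}$.
\item[\textbf{(A2)}] $N\ge3$, $T\geq1$, $c\in[1,\infty]$ and $0\le\sigma\le N^{-1/2}$.
\end{itemize}
The regularity of the even potential $U$ enters through a function $H$.
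\begin{itemize}
\item[\textbf{(U1)}] $U$ is a trigonometric polynomial, and $H(s):=s^2$.
\item[\textbf{(U2)}] $U$ is real analytic, and $H(s):=s^{d+2}$.
\item[\textbf{(U3)}] $U$ is smooth, and $H(s):=e^{\eps s}$ for an arbitrary fixed $\eps>0$.
\end{itemize}
Finally, we define
\begin{equation}\label{eq:Theta}
s:=\begin{cases}\Lambda T+\log N&\text{if }\sigma=0,\\ \log(\sqrt N/\sigma)&\text{if }\sigma>0,\end{cases}
\qquad\qquad\Theta:=T\,\min(c,\sqrt T)\,H(s).
\end{equation}

\begin{theorem}\label{thm:main}
Assume (A1), (A2) and one of (U1)--(U3). There is a constant $C$, depending only on $d$, $R$, $U$, and on $\eps$ in case (U3), with the following property. There are a random potential $w$ and a solution $g$ of \eqref{eq:Vlasov} on $[0,T]$ such that, whenever $C\Theta/N\le\delta^2\le1$,
\begin{equation}\label{eq:main}
\sup_{0\le t\le T}\Big(\|\mu_t-g_t\|+\|w_t\|_{C^2}+|\En(\mu_t)-\En(\mu_0)|\Big)\le C\delta
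\end{equation}
with probability at least $1-Ce^{-N\delta^2/C}$.

If $\hat U_k=0$ for $|k|>M$, where $M\geq1$, and $|\hat U_k|\le1$ for all $k$, then in case (U1) one can take $C=C_0M^{C_0}$ with $C_0=C_0(d,R)$.
\end{theorem}

\begin{rem}\label{rem:times}
The error tends to zero as soon as $\Theta=o(N)$. With $m=2$ in case (U1) and $m=d+2$ in case (U2), this means that $T$ is of smaller order than the following times.
\[
\begin{array}{l|c|c}
&c<\infty\text{ fixed}&c=\infty\\ \hline
\sigma=0&N^{1/(m+1)}&N^{2/(2m+3)}\\
\sigma=N^{-A}&N/\log^mN&(N/\log^mN)^{2/3}\\
\sigma=\exp(-N^a)&N^{1-ma}&N^{2(1-ma)/3}
\end{array}
\]
In case (U3) with $\sigma=N^{-A}$ we have $H(s)=N^{\eps(A+1/2)}$, and $\eps$ is arbitrary. Theorems \ref{thm:det} and \ref{thm:noise} follow.

The loss for $c=\infty$ comes only from our bound on the fastest particle. The constant $C$ is uniform in $c$. One may therefore let $c=c_N\to\infty$ slowly, which makes the limiting dynamics Newtonian and costs only a factor $c_N$ in $\Theta$.
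\end{rem}

\subsection{The rearrangement order and quasi-stationary states}

\begin{defi}
For probability densities $f,g$ on $\T^d\times\R^d$ we write $g\preceq f$ if
\[
\int(g-\lambda)_+\,dz\le\int(f-\lambda)_+\,dz\qquad\text{for all }\lambda\ge0 .
\]
\end{defi}

This is the usual order expressing that $g$ is more mixed than $f$. It implies $\|g\|_{L^p}\le\|f\|_{L^p}$ for all $p\in[1,\infty]$. If $f_0$ is a density, the solution in Theorem \ref{thm:main} satisfies $g_t\preceq f_0$, see \eqref{eq:order}.

For a bounded, compactly supported density $f_0$, let
\[
\mathcal K:=\{g\,:\,g\preceq f_0,\ \En(g)\le\En(f_0)\},
\]
and let $\mathcal K_0$ be the connected component of $f_0$ in $\mathcal K$, for the norm $\|\cdot\|$.

\begin{theorem}\label{thm:stability}
Let $U$ and $f_0$ be fixed. Let $c_N\to c\in[1,\infty]$, and define $\mathcal K$ with $h=h_c$. Let $T_N$ and $\sigma_N$ satisfy (A2) and $\Theta=o(N)$. Then the system with parameters $c_N,\sigma_N$ satisfies
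\[
\sup_{0\le t\le T_N}\dist(\mu_t,\mathcal K_0)\to0\qquad\text{in probability.}
\]
In particular, if $f_0$ is a strict local minimizer of $\En$ in $\{g\preceq f_0\}$, then $\sup_{t\le T_N}\|\mu_t-f_0\|\to0$ in probability.
\end{theorem}

The hypothesis of the last sentence is the energy--Casimir criterion, which goes back to Gardner \cite{Gar} and Arnold. If $f_0$ is a strict local minimizer up to translations in $x$, then $\mathcal K_0$ is the set of its translates. Thus spatially inhomogeneous states are covered as well.

\subsection{Specific examples}

\begin{example}[Lynden-Bell's exclusion principle]
Let $f_0$ be any bounded density with compact support, stable or not. On the event in Theorem \ref{thm:main},
\[
\frac1N\sum_{i=1}^N\varphi(z_i(t))\le\|f_0\|_\infty\int\varphi\,dz+C\delta\|\varphi\|_{H^{d+2}}
\]
for all $t\le T$ and all nonnegative $\varphi\in C_c^\infty(\T^d\times\R^d)$.
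\end{example}

\begin{example}[Monotone profiles]\label{ex:monotone}
Let $\hat U_k\ge0$ for $k\neq0$, and let $f_0=F(h(v))$ with $F$ bounded, nonincreasing and of bounded support. We claim that $\mathcal K=\{f_0\}$.

The uniform spatial density minimizes the potential energy. For the kinetic energy, let $g\preceq f_0$, $A_e=\{h\le e\}$ and $\lambda=F(e)$. Then
\[
\int_{A_e}g\le\lambda|A_e|+\int(g-\lambda)_+\le\lambda|A_e|+\int(f_0-\lambda)_+=\int_{A_e}f_0 .
\]
Since $\langle g,h\rangle=\int_0^\infty(1-\int_{A_e}g)\,de$, we obtain $\langle g,h\rangle\ge\langle f_0,h\rangle$. In case of equality we have, for almost every $e$, that $g\ge F(e)$ on $A_e$ and $g\le F(e)$ outside $A_e$. Hence $g=f_0$.

The profile therefore persists for the times in Remark \ref{rem:times}, however far it is from a Maxwellian.
\end{example}

\begin{example}[The Hamiltonian mean-field model]
Let $d=1$, $c=\infty$, $U=-\cos x$, and let $f_0$ be equal to $b:=1/(4\pi R)$ on $\{|v|\le R\}$ and zero elsewhere. Let $g\preceq f_0$ have spatial density $\rho$, and put $\bar\rho=1/(2\pi)$. Since $g\le b$, its kinetic energy is at least $\int\rho^3/(24b^2)\,dx$, with equality for $f_0$. Moreover,
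\[
\rho^3-\bar\rho^3-3\bar\rho^2(\rho-\bar\rho)\ge2\bar\rho(\rho-\bar\rho)^2,\qquad\Big|\int e^{ix}\rho\,dx\Big|^2\le\pi\int(\rho-\bar\rho)^2dx .
\]
It follows that
\[
\En(g)-\En(f_0)\ge\pi\Big(\frac{2R^2}3-\frac12\Big)\int(\rho-\bar\rho)^2dx .
\]
If $R^2>3/4$, every $g\in\mathcal K$ has $\rho=\bar\rho$, and then $g=f_0$ by Example \ref{ex:monotone}.

For $R^2<3/2$ the thermal equilibrium with the same energy is magnetized \cite{CDR}. The range $3/4<R^2<3/2$ contains the standard numerical example of a quasi-stationary state, $R^2=1.14$, see \cite{YBBDR}. For the exact Newtonian dynamics, this state survives on every time interval of length $o(N^{2/7})$.
\end{example}

\begin{example}[Truncated Coulomb interaction]\label{ex:Coulomb}
Let $\hat U_k=|k|^{-2}$ for $0<|k|\le M=N^\gamma$, and $\hat U_k=0$ otherwise. Let $f_0$ be as in Example \ref{ex:monotone}, and let $T_N$ be one of the times in Remark \ref{rem:times} for $m=2$, multiplied by $N^{-\eps}$.

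If $\gamma>0$ is small in terms of $\eps$, $d$ and $R$, the last assertion of Theorem \ref{thm:main} gives \eqref{eq:main} with an error tending to zero. The potential energy is nonnegative, and its initial expectation is $O(M^d/N)$. Hence $\sup_t\langle\mu_t,h\rangle\le\langle f_0,h\rangle+o(1)$ in probability. The argument of Section \ref{sec:limit}, with the kinetic energy in place of $\En$, yields $\sup_{t\le T_N}\|\mu_t-f_0\|\to0$ in probability.
\end{example}

\section{The set of mean fields}\label{sec:fields}

In this section and the next we work under the assumptions of Theorem \ref{thm:main}. We fix $\delta\le1$ such that $N\delta^2$ exceeds a sufficiently large multiple of $\Theta$. As $s\ge\log N$, we then have $T\le N\delta^2\le N$, and $N\delta^2$ also exceeds a large multiple of $\log N$. Powers of $N$ can therefore be absorbed in factors $e^{-N\delta^2/C}$.

For potentials of degree $M$, all constants below are polynomial in $M$. To ensure this, Gronwall's inequality is only used on intervals of length at most $1/\Lambda$, except in \eqref{eq:Gronwall}, where the exponential factor is displayed.

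We repeatedly use the exponential inequality for a continuous real martingale $L$ with $L_0=0$ and $\langle L\rangle\le q$:
\begin{equation}\label{eq:martingale}
\Prob\big(\sup_t|L_t|\ge a\big)\le2e^{-a^2/(2q)} .
\end{equation}

\subsection{Energy and speed}

\begin{lemma}\label{lem:good}
There are a number $V$, with $1\le V\le C\min(c,\sqrt T)$, and an event $G$, with $\Prob(G^c)\le Ce^{-N\delta^2/C}$, such that on $G$, for all $i$ and all $t,t'\in[0,T]$ with $|t-t'|\le1$,
\[
|\En(\mu_t)-\En(\mu_0)|\le C\delta,\qquad|\nabla h(v_i(t))|\le V,\qquad\sigma|B_i(t)-B_i(t')|\le\delta .
\]
The number $V$ does not depend on $\delta$.
\end{lemma}

\begin{proof}
By \eqref{eq:martingale} and $\sigma^2\le1/N$, the third property fails with probability at most $CNTe^{-N\delta^2/C}$.

Since $U$ is even, It\^o's formula gives
\[
d\En(\mu_t)=\frac\sigma N\sum_i\nabla h(v_i)\cdot dB_i+\frac{\sigma^2}{2N}\sum_i\Delta h(v_i)\,dt .
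\]
Let $\theta$ be the first time at which $|\En(\mu_t)-\En(\mu_0)|=(d+1)\delta$. Before $\theta$ we have $\langle\mu_t,h\rangle\le C$. By \eqref{eq:h}, the martingale part then has quadratic variation at most $C\sigma^2T/N\le C/N$. The drift contributes at most $d\sigma^2T\le d\delta$. Thus $\Prob(\theta\le T)\le2e^{-N\delta^2/C}$.

For the speeds we use the energy of a single particle:
\[
d\big(h(v_i)+\Phi(t,x_i)\big)=\partial_t\Phi(t,x_i)\,dt+\sigma\nabla h(v_i)\cdot dB_i+\frac{\sigma^2}2\Delta h(v_i)\,dt .
\]
Before $\theta$,
\[
|\partial_t\Phi|\le\frac CN\sum_j|\nabla h(v_j)|\le C\langle\mu_t,h\rangle^{1/2}\le C .
\]
Hence $h(v_i(t))\le C_1T+|L_i(t)|$ for $t\le\min(\theta,T)$, where $L_i$ is the martingale part and $C_1\ge1$. Stop $L_i$ when $h(v_i)$ reaches $2C_1T$. Its quadratic variation is then at most $4C_1T^2/N$. By \eqref{eq:martingale}, it reaches the size $C_1T$ with probability at most $2e^{-N/8}$. Outside these $N$ events we have $h(v_i)\le2C_1T$ for all $i$, and we take $V=\min(c,2\sqrt{C_1T})$.
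\end{proof}

\subsection{Counting the fields}

For $\tau>0$, let $\mathcal A$ be the set of all potentials $\Phi:[0,\tau]\times\T^d\to\R$ generated by solutions of \eqref{eq:particles} with $\sigma=0$ and $\max_i|\nabla h(v_i(0))|\le V$. We equip $\mathcal A$ with the distance $\sup_t\|\Phi_t-\Phi_t'\|_{C^2}$. The point of the next lemma is that the bound is independent of $N$.

\begin{lemma}\label{lem:net}
There is a constant $a_0\in(0,1/\Lambda]$ such that the following holds for $\tau\le a_0/V$ and $s\ge1$. There is a subset $\mathcal N\subset\mathcal A$ with $\log\#\mathcal N\le CH(s)$ such that every element of $\mathcal A$ is within distance $e^{-s}$ of $\mathcal N$.
\end{lemma}

\begin{proof}
It suffices to cover $\mathcal A$ by $e^{CH(s)}$ sets of diameter at most $e^{-s}$, and to pick one element of $\mathcal A$ in each set that meets it.

\emph{Step 1: Extension to complex times.} In cases (U1) and (U2) we have $|\hat U_k|\le Ce^{-4a|k|}$ for some $a\in(0,1]$. For degree $M$ we take $a=1/M$. Thus $\nabla U$ extends holomorphically and boundedly to $\{|\mathrm{Im}\,x|\le2a\}$.

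Let $v\in\R^d$ and $\xi\in\mathbb C^d$ with $|\xi|\le1/4$. Since $c\geq1$,
\[
c^{-2}|2v\cdot\xi+\xi\cdot\xi|\le\frac{|v|}{2c}+\frac1{16}\le\frac12\Big(1+\frac{|v|^2}{c^2}\Big).
\]
Therefore $\nabla h(v)=v/\sqrt{1+v\cdot v/c^2}$ extends holomorphically to such points $v+\xi$, and $|\nabla h(v+\xi)|\le2|\nabla h(v)|+2$.

Consider the complex neighbourhood of the initial state given by
\[
|x_i-x_i(0)|\le a,\qquad|v_i-v_i(0)|\le1/4\qquad\text{for all }i.
\]
On it the vector field of \eqref{eq:particles} is holomorphic, with $|\dot x_i|\le4V$ and $|\dot v_i|\le C$. Apply Cauchy's existence theorem with the maximum norm over the particles. If $a_0$ is small, independently of $N$, the solution extends holomorphically to $|t|\le2a_0/V$ and stays in this neighbourhood. Hence
\[
\rho_k(t):=\frac1N\sum_je^{-ik\cdot x_j(t)}
\]
is holomorphic for $|t|\le2\tau$, with $|\rho_k|\le e^{a|k|}$.

\emph{Step 2: Rounding the coefficients.} We have $\Phi=\sum_k\hat U_k\rho_k(t)e^{ik\cdot x}$. By Cauchy's estimates,
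\[
\Phi(t,x)=\sum_{k\in\Z^d}\sum_{n\ge0}\Phi_{kn}(t/\tau)^ne^{ik\cdot x},\qquad|\Phi_{kn}|\le Ce^{-3a|k|}2^{-n}.
\]
The terms with $|k|>Cs$ or $n>Cs$ contribute at most $e^{-s}/4$ to the $C^2$-norm on $[0,\tau]$. There remain at most $Cs^{d+1}$ coefficients in case (U2), and at most $Cs$ nonzero ones in case (U1).

Each remaining coefficient lies in a bounded disc. Divide this disc into $e^{C's}$ pieces of diameter at most $e^{-Cs}$, with $C$ large. Two potentials whose remaining coefficients lie in the same pieces are at distance at most $e^{-s}$. The number of classes is at most $\exp(Cs^{d+2})$ in case (U2) and $\exp(Cs^2)$ in case (U1).

\emph{Step 3: Smooth potentials.} In case (U3), take $a_0=1/\Lambda$. Differentiating the equations and using \eqref{eq:h}, we find by induction on $n\ge1$ that
\[
|x_i^{(n)}|\le C_nV^n,\qquad|v_i^{(n)}|\le C_nV^{n-1}\qquad\text{on }[0,\tau].
\]
So the functions $(\theta,x)\mapsto\Phi(\tau\theta,x)$ are bounded in $C^n([0,1]\times\T^d)$ for every $n$. By \cite{KT}, a bounded subset of $C^n([0,1]\times\T^d)$ can be covered by $\exp(C\eta^{-(d+1)/n})$ sets of diameter $\eta$ in the supremum norm. We apply this to $\Phi$, $\nabla\Phi$ and $D^2\Phi$, with $\eta=e^{-s}/C$ and $n\ge(d+1)/\eps$.
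\end{proof}

\subsection{Predicting the field in the presence of noise}

The noise displaces each particle by about $\sigma$. We show that it changes the field only by about $\sigma/\sqrt N$. This gain compensates for the sum over all particles in Girsanov's formula.

\begin{lemma}\label{lem:prediction}
Let $\sigma>0$ and $\tau\le1/\Lambda$. Start \eqref{eq:particles} from an arbitrary deterministic state. Let $\Phi$ be its potential, and let $\Phi^0$ be the potential of the noiseless solution starting from the same state. Then, for a constant $\kappa>0$,
\[
\E\exp\Big(\frac{\kappa N}{\sigma^2}\int_0^\tau\|\nabla\Phi_t-\nabla\Phi^0_t\|_\infty^2\,dt\Big)\le2^\tau .
\]
\end{lemma}

\begin{proof}
Let $Z^0(\theta,Z)$ denote the noiseless flow, with positions $x_j^0$, and put
\[
G_k(\theta,Z):=\frac1N\sum_je^{-ik\cdot x^0_j(\theta,Z)} .
\]
Differentiate the flow along a unit vector in the variable $v_i$. The derivative $\xi=(\xi^x_j,\xi^v_j)_j$ solves
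\[
\dot\xi_j^x=D^2h(v_j^0)\,\xi_j^v,\qquad\dot\xi_j^v=-\frac1N\sum_lD^2U(x_j^0-x_l^0)(\xi_j^x-\xi_l^x).
\]
Hence $\sum_j|\xi_j|\le C$ for $\theta\le1/\Lambda$. The second derivative solves the same linear system with zero initial data and a source whose $\ell^1$-norm is at most $C\sum_j|\xi_j|^2\le C$. It is therefore bounded in $\ell^1$ as well. For $k\ne0$ we conclude that
\[
|\nabla_{v_i}G_k|\le\frac{C|k|}N,\qquad|\Delta_{v_i}G_k|\le\frac{C|k|^2}N .
\]

Fix $t\le\tau$ and apply It\^o's formula to $u\mapsto G_k(t-u,Z(u))$. The first-order drift cancels, because $G_k$ is transported by the noiseless flow. Writing $\rho_k$ and $\rho_k^0$ for the Fourier coefficients of the two spatial statistics, we get
\[
\rho_k(t)-\rho_k^0(t)=\sigma\sum_i\int_0^t\nabla_{v_i}G_k\cdot dB_i+\frac{\sigma^2}2\sum_i\int_0^t\Delta_{v_i}G_k\,du .
\]
The real and imaginary parts of the martingale have quadratic variation at most $C|k|^2\sigma^2/N$. The last term is bounded by $C|k|^2\sigma^2\le C|k|^2\sigma/\sqrt N$.

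Consider the Orlicz norm $\|X\|_\psi:=\inf\{b>0:\E e^{|X|^2/b^2}\le2\}$. By \eqref{eq:martingale},
\[
\|\rho_k(t)-\rho_k^0(t)\|_\psi\le C|k|^2\sigma/\sqrt N .
\]
Since $\sum_k|k|^3|\hat U_k|<\infty$, the triangle inequality shows that $X_t:=\|\nabla\Phi_t-\nabla\Phi_t^0\|_\infty$ satisfies $\E\exp(\kappa NX_t^2/\sigma^2)\le2$ for a constant $\kappa>0$. By Jensen's inequality in time,
\[
\E\exp\Big(\frac{\kappa N}{\sigma^2\tau}\int_0^\tau X_t^2\,dt\Big)\le2 .
\]
As $\tau\le1$, Jensen's inequality for the concave function $y\mapsto y^\tau$ gives the claim.
\end{proof}

\section{Proof of the shadowing result}\label{sec:proof}

\subsection{The comparison solution}
Let $V$ be as in Lemma \ref{lem:good}. Divide $[0,T]$ into $n_*=\lceil TV/a_0\rceil$ intervals $[t_n,t_{n+1}]$ of equal length $\tau\le a_0/V$. Let $\mathcal N$ be the set from Lemma \ref{lem:net}, with $s$ as in \eqref{eq:Theta}. Let $\mathcal F$ be the set of potentials on $[0,T]\times\T^d$ obtained by concatenating $n_*$ elements of $\mathcal N$. Then
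\begin{equation}\label{eq:count}
\log\#\mathcal F\le Cn_*H(s)\le C\Theta .
\end{equation}
Each $\Psi\in\mathcal F$ is, at every time, the convolution of $U$ with a probability measure. In particular $\|\nabla\Psi\|_\infty\le\|\nabla U\|_\infty$ and $\|D^2\Psi\|_\infty\le\|D^2U\|_\infty$.

For $\Psi\in\mathcal F$, an initial point $z$ and a continuous path $W$ with $W(0)=0$, the test particle equation
\begin{equation}\label{eq:test}
dx=\nabla h(v)\,dt,\qquad dv=-\nabla\Psi(t,x)\,dt+\sigma\,dW
\end{equation}
has a unique solution $\phi_t^\Psi(z,W)$. Let $f_t^\Psi$ be its law when $z$ has law $f_0$ and $W$ is an independent Brownian motion. It solves
\begin{equation}\label{eq:linear}
\partial_tf^\Psi+\dive_x(\nabla h\,f^\Psi)-\dive_v(\nabla\Psi\,f^\Psi)=\frac{\sigma^2}2\Delta_vf^\Psi .
\end{equation}
In the variables $(x,v-\sigma W)$, equation \eqref{eq:test} is a divergence-free ordinary differential equation. So $\phi_t^\Psi(\cdot,W)$ preserves volume. If $f_0$ is a density, then $f_t^\Psi=\E[f_0\circ\phi_t^\Psi(\cdot,W)^{-1}]$, and Jensen's inequality gives
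\begin{equation}\label{eq:order}
f_t^\Psi\preceq f_0 .
\end{equation}

We now select a random element $\widehat\Phi\in\mathcal F$. Fix an enumeration of $\mathcal N$. On $[t_n,t_{n+1})$, let $\Phi^0$ be the potential of the noiseless solution that starts from $Z(t_n)$ at time $t_n$. If all speeds at time $t_n$ are at most $V$, let $\widehat\Phi$ on this interval be the first element of $\mathcal N$ within distance $e^{-s}$ of $\Phi^0$, after the obvious shift in time. Otherwise take the first element of $\mathcal N$. The process $\widehat\Phi$ is adapted. We define
\[
g:=f^{\widehat\Phi},\qquad w:=\widehat\Phi-U*g^x .
\]
By \eqref{eq:linear}, $g$ solves \eqref{eq:Vlasov}. Neither $g$ nor $w$ depends on $\delta$.

\subsection{Independent particles}
Let $\mathcal T:=[0,T]\cap N^{-2}\Z$. This set has at most $N^3+1$ elements.

\begin{lemma}\label{lem:union}
Let $(z_i,W_i)$, $1\le i\le N$, be independent copies of the pair $(z,W)$ above, and put
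\[
\mu_t^\Psi:=\frac1N\sum_i\delta_{\phi_t^\Psi(z_i,W_i)} .
\]
With probability at least $1-e^{-N\delta^2/4}$,
\[
\|\mu_t^\Psi-f_t^\Psi\|\le2C_*\delta\qquad\text{for all }\Psi\in\mathcal F\text{ and all }t\in\mathcal T .
\]
\end{lemma}

\begin{proof}
Fix $\Psi$ and $t$, and let $D=\|\mu_t^\Psi-f_t^\Psi\|$. This is the Hilbert norm of an average of independent centred vectors, so $\E D\le C_*/\sqrt N\le C_*\delta$. Changing one pair $(z_i,W_i)$ changes $D$ by at most $b=2C_*/N$. For such a function of $N$ independent variables, McDiarmid's inequality \cite{McD} states that $\Prob(D\ge\E D+a)\le\exp(-2a^2/(Nb^2))$. Hence $\Prob(D>2C_*\delta)\le e^{-N\delta^2/2}$. We sum over $\mathcal F\times\mathcal T$, using \eqref{eq:count} and the fact that $N\delta^2$ exceeds a large multiple of $\Theta$.
\end{proof}

\subsection{The interacting system}

\begin{proof}[Proof of Theorem \ref{thm:main}]
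Let $G$ be the event from Lemma \ref{lem:good}. The main task is to prove that
\begin{equation}\label{eq:grid}
\Prob\Big(G\cap\Big\{\max_{t\in\mathcal T}\|\mu_t-g_t\|>C\delta\Big\}\Big)\le Ce^{-N\delta^2/C} .
\end{equation}

\emph{Step 1: The case $\sigma=0$.} Here $\Phi^0=\Phi$, so that $\|\nabla\Phi-\nabla\widehat\Phi\|_\infty\le e^{-s}$ on $G$. Let $(\hat x_i,\hat v_i)$ be the test particle in the potential $\widehat\Phi$ starting at $z_i(0)$. The quantity $e_i=|x_i-\hat x_i|+|v_i-\hat v_i|$ satisfies $\dot e_i\le\Lambda e_i+e^{-s}$. Therefore
\begin{equation}\label{eq:Gronwall}
e_i(t)\le e^{\Lambda T-s}=\frac1N\qquad\text{for }t\le T .
\end{equation}
Thus $\|\mu_t-\mu_t^{\widehat\Phi}\|\le C/N$ on $G$. The bound of Lemma \ref{lem:union} holds for all $\Psi\in\mathcal F$ simultaneously, so it holds for the random choice $\Psi=\widehat\Phi$. This proves \eqref{eq:grid}.

\emph{Step 2: Change of measure for $\sigma>0$.} Define
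\[
b_i(t):=\frac1\sigma\big(\nabla\Phi-\nabla\widehat\Phi\big)(t,x_i(t)),\qquad L_t:=\sum_i\int_0^tb_i\cdot dB_i .
\]
The processes $b_i$ are adapted and bounded. Let $\Q$ be the probability measure with density $\exp(L_T-\frac12\langle L\rangle_T)$ with respect to $\Prob$. By Girsanov's theorem, under $\Q$ the processes $W_i=B_i-\int_0^\cdot b_i\,dt$ are independent Brownian motions. They are independent of $Z(0)$, and the law of $Z(0)$ is unchanged. Moreover,
\[
dv_i=-\nabla\widehat\Phi(t,x_i)\,dt+\sigma\,dW_i .
\]
By pathwise uniqueness for \eqref{eq:test}, on the event $\{\widehat\Phi=\Psi\}$ we have $z_i(t)=\phi_t^\Psi(z_i(0),W_i)$ for all $i$, and hence $\mu_t=\mu_t^\Psi$. Lemma \ref{lem:union}, applied under $\Q$, shows that the event
\[
A:=\Big\{\max_{t\in\mathcal T}\|\mu_t-g_t\|>2C_*\delta\Big\}
\]
satisfies $\Q(A)\le e^{-N\delta^2/4}$.

\emph{Step 3: The cost of the change of measure.} On $G$ we have $\|\nabla\Phi^0-\nabla\widehat\Phi\|_\infty\le e^{-s}=\sigma/\sqrt N$. Therefore, on $G$,
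\[
\langle L\rangle_T\le2T+2Y,\qquad Y:=\frac N{\sigma^2}\int_0^T\|\nabla\Phi_t-\nabla\Phi_t^0\|_\infty^2\,dt .
\]
Condition successively at the times $t_n$. The Markov property and Lemma \ref{lem:prediction} give $\E e^{\kappa Y}\le2^T$. Put $K=N\delta^2/8$. Since $K$ exceeds a large multiple of $T$,
\[
\Prob\big(G\cap\{\langle L\rangle_T>K/2\}\big)\le2^Te^{-\kappa(K/4-T)}\le e^{-N\delta^2/C} .
\]
Next,
\[
\log\frac{d\Prob}{d\Q}=\Big(-L_T-\frac12\langle L\rangle_T\Big)+\langle L\rangle_T .
\]
The exponential of the bracket has $\Prob$-expectation one, so the bracket exceeds $K/2$ with probability at most $e^{-K/2}$. Splitting according to whether $d\Prob/d\Q\le e^K$, we obtain
\[
\Prob(G\cap A)\le e^K\Q(A)+e^{-K/2}+e^{-N\delta^2/C}\le Ce^{-N\delta^2/C} .
\]
This is \eqref{eq:grid} for $\sigma>0$.

\emph{Step 4: Intermediate times.} Let $t,t'\in[0,T]$ with $|t-t'|\le N^{-2}$. On $G$,
\[
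|z_i(t)-z_i(t')|\le CVN^{-2}+\delta\le C\delta,
\]
and hence $\|\mu_t-\mu_{t'}\|\le C\delta$. For any $\Psi\in\mathcal F$, a test particle has mean speed at most $CT\le CN$. So $\|f^\Psi_t-f^\Psi_{t'}\|\le C/N$. Together with \eqref{eq:grid} and Lemma \ref{lem:good}, this bounds the first and third terms of \eqref{eq:main} with the required probability.

\emph{Step 5: The external potential.} We write
\[
w=(\widehat\Phi-\Phi^0)+(\Phi^0-\Phi)+U*(\mu^x-g^x).
\]
On $G$ the first term is at most $e^{-s}\le1/N$ in $C^2$. For the second term, apply Gronwall's inequality in the maximum norm over the particles on $[t_n,t_{n+1}]$. On $G$, the noisy and noiseless solutions differ there by at most
\[
C\max_i\sup_{t_n\le t\le t_{n+1}}\sigma|B_i(t)-B_i(t_n)|\le C\delta .
\]
Hence $\|\Phi^0-\Phi\|_{C^2}\le C\delta$. The third term is at most $C\delta$ by \eqref{eq:fieldnorm} and Step 4.
\end{proof}

\section{The long-time limit of the $N$-particle system}\label{sec:limit}

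\begin{proof}[Proof of Theorem \ref{thm:stability}]
Choose $\delta_N\to0$ with $N\delta_N^2\ge C\Theta$. Then $N\delta_N^2\to\infty$, so \eqref{eq:main} holds on events whose probability tends to one. It suffices to prove the convergence along any subsequence of $N$ and any choice of realizations in these events. We write $\mu^N$ and $g^N$ for these realizations, and $\En_N$ for the energy with $h=h_{c_N}$.

\emph{Step 1: Compactness.} We have $\|\mu_0^N-f_0\|\to0$, the supports of the $\mu_0^N$ are uniformly bounded, and $h_{c_N}\to h_c$ locally uniformly. Hence $\En_N(\mu_0^N)\to\En(f_0)$, and by \eqref{eq:main},
\begin{equation}\label{eq:energylimit}
\sup_{t\le T_N}|\En_N(\mu_t^N)-\En(f_0)|\to0 .
\end{equation}
Since $h_{c_N}\ge h_1$, all the measures $\mu_t^N$ lie in a set $\{f:\langle f,h_1\rangle\le C\}$ of probability measures. This set is compact for $\|\cdot\|$.

The trajectories $S_N=\{\mu_t^N:t\le T_N\}$ are compact and connected. By Blaschke's selection theorem, a subsequence converges in Hausdorff distance to a compact set $S$. This set is connected and contains $f_0$.

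\emph{Step 2: Identification of the limit points.} Let $\nu\in S$, say $\mu^N_{t_N}\to\nu$. Then $\|g^N_{t_N}-\nu\|\to0$. Let $\lambda\geq0$, and let $\varphi\in C_c^\infty(\T^d\times\R^d)$ satisfy $0\le\varphi\le1$. By \eqref{eq:order},
\[
\langle g^N_{t_N},\varphi\rangle-\lambda\int\varphi\le\int(g^N_{t_N}-\lambda)_+\le\int(f_0-\lambda)_+ .
\]
The left-hand side passes to the limit. The choice $\lambda=\|f_0\|_\infty$ shows that $\nu$ has a bounded density. Taking the supremum over $\varphi$ for each $\lambda$ then gives $\nu\preceq f_0$.

The potential energy is continuous under narrow convergence. The functions $h_{c_N}$ are nonnegative and converge locally uniformly, so
\[
\langle\nu,h_c\rangle\le\liminf_{N\to\infty}\langle\mu^N_{t_N},h_{c_N}\rangle .
\]
By \eqref{eq:energylimit}, $\En(\nu)\le\En(f_0)$.

\emph{Step 3: Conclusion.} We have shown that $S\subset\mathcal K$. As $S$ is connected and contains $f_0$, it lies in $\mathcal K_0$. Every subsequence thus has a further subsequence along which $\sup_{t\le T_N}\dist(\mu^N_t,\mathcal K_0)\to0$, which proves the first assertion. If $f_0$ is a strict local minimizer, it is an isolated point of $\mathcal K$, and $\mathcal K_0=\{f_0\}$.
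\end{proof}

\end{document}
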